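\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\p}{\partial}
\newcommand{\D}{{\cal D}}
\newcommand{\C}{{\bf C}}
\newcommand{\ord}{\mathop{\rm ord}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\title{\sc Smooth potentials admitting a polynomial integral\\ in the dynamics of a rigid body}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

The oldest conservative systems on $S^2$ with an integral of degree higher than two in momenta come from the motion of a rigid body about a fixed point. In an axially symmetric force field this motion is described by
\begin{equation}\label{EP}
\dot M=M\times AM+\gamma\times\nabla V(\gamma),\qquad \dot\gamma=\gamma\times AM ,
\end{equation}
where $M\in{\bf R}^3$, $\gamma\in S^2$, $A={\rm diag}(a_1,a_2,a_3)$, and $I_j=1/a_j>0$ are the moments of inertia. The energy $H=\frac12(AM,M)+V$ and the area integral $s=(M,\gamma)$ are conserved. On each level $O_s$ of the area integral we have a Hamiltonian system with two degrees of freedom. For $s=0$ it is a conservative system on $S^2$, see \cite{BKF}.

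Kovalevskaya \cite{Kov} found an integral of fourth degree for $I_1=I_2=2I_3$ and a linear potential. For $s=0$, Goryachev and Chaplygin found a cubic integral when $I_1=I_2=4I_3$, and they extended the case of Kovalevskaya by quadratic terms, see \cite{BM,Gor}. Selivanova \cite{Se} constructed smooth systems with an integral of fourth degree on other metrics of revolution and showed that they differ from those of Kovalevskaya and Goryachev. For later examples and the classification problem on $S^2$ see \cite{DM,BMMT}.

Does the rigid body itself have further integrable potentials? As far as we know, nonexistence of integrals of arbitrary degree has been proved only within fixed finite-dimensional families. Linear potentials were treated by Husson \cite{Hu}, Ziglin \cite{Z}, Kozlov and Treshchev \cite{KT1} and Maciejewski and Przybylska \cite{MP}, see also \cite{K24}. Quadratic potentials for an asymmetric body were treated by Kozlov and Onishchenko \cite{KO}. Several of these papers allow analytic or meromorphic integrals.

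Here the potential is an arbitrary {\it smooth} function, that is, of class $C^\infty$ on the whole configuration space. A {\it polynomial integral} is a polynomial in $M$, of any degree, with smooth coefficients. Potentials are taken up to an additive constant. Our results are as follows.

\begin{theo}\label{th1}
Let $I_1=I_2\ne I_3$, let $V$ be a smooth function on $S^2$, and fix $s\in\bf R$. System (\ref{EP}) has a polynomial integral on $O_s$ which is not a polynomial in $H$ if and only if one of the following holds:
\begin{enumerate}
\item $V=V(\gamma_3)$ (Lagrange);
\item $I_1=2I_3$ and $V=c_1\gamma_1+c_2\gamma_2$ (Kovalevskaya);
\item $s=0$, $I_1=4I_3$ and $V=c_1\gamma_1+c_2\gamma_2$ (Goryachev--Chaplygin);
\item $s=0$, $I_1=2I_3$ and $V=c_1\gamma_1+c_2\gamma_2+c_3(\gamma_1^2-\gamma_2^2)+c_4\gamma_1\gamma_2$ (Chaplygin, Goryachev).
\end{enumerate}
\end{theo}

For an asymmetric body the field need not have an axis of symmetry. For $g\in SO(3)$ let $\gamma^j=g^{-1}e_j$ be the vectors of the fixed frame, seen from the body.

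\begin{theo}\label{th2}
Let $I_1,I_2,I_3$ be distinct and let $V$ be a smooth function on $SO(3)$. The system with Hamiltonian $H=\frac12(AM,M)+V$ has commuting polynomial integrals $F_1,F_2$ with $H,F_1,F_2$ functionally independent if and only if
\begin{equation}\label{Bog}
V=\sum_{i,j}c_{ij}\,(A^{-1}\gamma^i,\gamma^j)
\end{equation}
for a constant symmetric matrix $(c_{ij})$.
\end{theo}

The integrability of (\ref{Bog}), with integrals of degree at most two, is a theorem of Bogoyavlensky \cite{Bo}. The two theorems solve the problem of the fourth polynomial integral for every non-spherical body.

\begin{coro}\label{cor}
Suppose that $I_1,I_2,I_3$ are not all equal and $V$ is smooth on $S^2$. System (\ref{EP}) has a polynomial integral functionally independent of $H$ and $s$ exactly in the cases of Lagrange and Kovalevskaya, and in the case $V=c\,(A^{-1}\gamma,\gamma)$ of Euler, Clebsch and Brun.
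\end{coro}

Smoothness is essential: the term $c/\gamma_3^2$ may be added in case 4, see \cite{Gor}, and \cite{Y} for other singular potentials. We do not treat the spherical body, nor a single level $O_s$ for an asymmetric body.

The conditions in Section 3 are modelled on those of Kozlov and Treshchev \cite{KT2} for systems with exponential interaction. Section 4 starts from Poincar\'e's method of resonant tori, and the passage to leading forms in Section 5 is a version of Ziglin's lemma \cite{Z}.

\medbreak
In Section 2 we show that an integrable potential of a symmetric body has finitely many harmonics and that the highest one is a polynomial. In Section 3 we obtain necessary conditions from the behaviour at complex infinity. Section 4 deals with the asymmetric body. The theorems are proved in Section 5.

\section{Existence and form of the highest harmonic}

In Sections 2 and 3 we take $A={\rm diag}(1,1,1+b)$ with $b>-1$, $b\ne0$, and fix $s$. We assume that $V$ is not a function of $\gamma_3$ alone. Let $F$ be a polynomial integral on $O_s$ which is not a polynomial in $H$, of the least possible degree $n$.

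Let $\gamma=(\sin\theta\sin\varphi,\sin\theta\cos\varphi,\cos\theta)$, and let $p$ and $L=M_3$ be the momenta conjugate to $\theta$ and $\varphi$. Put $u=i\theta$, $\psi=i\varphi$ and multiply the time by $i$. The equations remain canonical in the pairs $(u,p)$, $(\psi,L)$, with
$$H=K+sL\frac{\cosh u}{\sinh^2u}-\frac{s^2}{2\sinh^2u}+V,\qquad K=\frac{p^2+aL^2}{2},\qquad a=b-\frac1{\sinh^2u}.$$
We write $V=\sum V_m(u)e^{m\psi}$ and
$$X=\{\cdot,K\}=p\,\p_u-\tfrac12a'L^2\p_p+aL\,\p_\psi .$$

Let $Z$ be a polynomial in $p,L$ of bounded degree with a single harmonic in $\psi$. If we divide the equation $XZ=R$ by $p$ and discard the remainder, we get a linear differential system for the coefficients of $Z$, with matrix polynomial in $a,a'$. Hence in the half-plane ${\rm Re}\,u>0$ the function $Z$ continues analytically wherever $R$ does.

We call a function {\it of regular type} at $u_0$ if it is a finite sum of terms $\nu^e(\log\nu)^jh(\nu)$, where $\nu=u-u_0$, $e\in\C$ and $h$ is holomorphic at $0$. At infinity we take $\nu=e^{-u}$. Solutions of a linear system with a Fuchsian singularity and a right-hand side of regular type are of regular type. A smooth function which is of regular type on each side of a point is analytic there.

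The flow of $K$ is the geodesic flow of the round sphere composed with a rotation of angular velocity $bL$. Since $b\neq0$, its trajectories are dense on a dense set of the tori $K,L={\rm const}$. So a polynomial in $p,L$ annihilated by $X$ is a polynomial in $K,L$.

In particular, the leading form of $F$ is a polynomial $P(K,L)$, and $P_L\ne0$ by the choice of $n$. Subtract from $F$ first $P(H,L)$, and then a polynomial in $H,L$ which removes the terms of degree $n-1$. The part $G$ of degree $n-2$ of what remains is smooth on $T^*S^2$ and satisfies $XG=P_LV_\psi$.

Write the $m$-th harmonic of $G$, $m\ne0$, as $(\alpha+p\beta)e^{m\psi}$, where $\alpha,\beta$ are polynomials in $K,L$ with coefficients depending on $u$. With $T=p^2=2K-aL^2$ we get
\begin{equation}\label{ab}
\alpha'+maL\beta=0,\qquad T\beta'+\tfrac12T'\beta+maL\alpha=mP_LV_m .
\end{equation}
The polynomial $P_L$ is a product of factors $L$ and $K-cL^2$. We call $(K,L)=(1,0)$, respectively $(c,1)$, its {\it roots}. The homogeneous system (\ref{ab}) has the solutions
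\begin{equation}\label{S}
\alpha\pm\sqrt T\beta=c_\pm e^{\mp mS},\qquad S=\int\frac{aL\,du}{\sqrt T}.
\end{equation}
At a root of multiplicity $r$, the $(r-1)$-jet of $(\alpha,\beta)$ in the transversal parameter is the jet of a family of solutions (\ref{S}). These jets determine $\alpha,\beta$, whose degrees in momenta are less than that of $P_L$. Consequently:

\medbreak\noindent
$(*)$ Away from the zeros of $T$ at the roots, the coefficients of $\alpha,\beta$ are linear combinations of the parameter derivatives of $e^{\pm mS}$ and $T^{-1/2}e^{\pm mS}$ at the roots. If $(\alpha,\beta)\ne0$, then one of the jets is nonzero, and its first nonzero coefficient solves the homogeneous system.

\begin{prop}\label{fin}
We have $V_m=0$ for $|m|>2n$. For $m\ne0$ the function $V_me^{m\psi}$ is analytic on $S^2$.
\end{prop}

\noindent{\em Proof.} Let $|m|>2n$. Since $G$ is smooth at the poles, the coefficients of $\alpha,\beta$ are $O(\sin^{|m|-2n+4}\theta)$. If $V_m\ne0$, then $(*)$ gives a root and a nonzero smooth solution of the homogeneous system on $0<\theta<\pi$ for which $\alpha\pm\sqrt T\beta\to0$ at both poles. For $L=0$ the solutions are constant, so $L=1$ and
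$$S=\pm\int\frac{a\,d\theta}{\sqrt{a-2K}},\qquad a=b+\frac1{\sin^2\theta}>0 .$$
Suppose that $a-2K$ has no zeros. The integrand is symmetric about the equator and behaves like $\pm1/\sin\theta$ at the poles. Each of the functions $e^{\pm mS}$ is then unbounded at one of the poles, so $c_\pm=0$.

Otherwise let $\theta_0$ be the first zero. On $(0,\theta_0)$ one exponential is unbounded at the pole and must be absent. Hence $\alpha=\pm\sqrt T\beta$, and the modulus of this function increases with $\theta$ or vanishes identically. It tends to $0$ at $\theta_0$, so it vanishes. The same holds on $(\pi-\theta_0,\pi)$. Between these intervals $|\alpha\pm\sqrt T\beta|$ is constant, hence zero. This contradiction proves the first statement.

At the poles and at the zeros of $T$, the function $S$ has at worst a logarithmic singularity. By $(*)$ and (\ref{ab}), $V_m$ is of regular type on each side of every point of $0\le\theta\le\pi$. Being smooth, it is analytic. \hfill$\Box$

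\medbreak
Let $k\ge1$ be the highest harmonic of $V$. Put
$$v=V_k=\sinh^ku\;f(\cosh u),\qquad B=ve^{k\psi},\qquad W=\log v,\qquad H_+=K+B .$$
Give $p$ and $L$ the weight $1$, and $e^{m\psi}$ the weight $2m/k$. Since $X$ is injective on nonzero harmonics, descending induction on $d$ shows that the part of $F$ of degree $d$ contains only harmonics with $|m|\le k(n-d)/2$. Hence we have finite sums
$$F=F_++\sum_{\delta>0}F^{(\delta)},\qquad H=H_++\sum_{\delta>0}H^{(\delta)},$$
where $F_+$, $F^{(\delta)}$, $H^{(\delta)}$ have the weights $n$, $n-\delta$, $2-\delta$. The harmonic $V_me^{m\psi}$ belongs to $H^{(\delta_m)}$ with $\delta_m=2-2m/k$. The two terms containing $s$ belong to $H^{(1)}$ and $H^{(2)}$.

With $\D=\{\cdot,H_+\}$ we have $\D F_+=0$ and
\begin{equation}\label{depth}
\D F^{(\delta)}=-\{F_+,H^{(\delta)}\}-\sum_{0<\delta'<\delta}\{F^{(\delta-\delta')},H^{(\delta')}\}.
\end{equation}
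Only harmonics divisible by $k$ occur in $F_+$, since the lowest other one would be annihilated by $X$. So $F_+$ is a polynomial in $p,L,B$, and its part free of $B$ is $P(K,L)$.

\begin{prop}\label{top}
The function $f$ is a polynomial.
\end{prop}

\noindent{\em Proof.} Suppose that it is not. We first find a straight path in ${\rm Re}\,u>0$ along which $a,a'$ converge and
\begin{equation}\label{eta}
W'\to\infty,\qquad (1/W')'\to\eta\in(-1,0].
\end{equation}

If $f$ is not entire, take a singular point $u_0$ of $v$ on the boundary of the largest strip $|{\rm Re}\,u|<R$ in which $v$ is holomorphic. By $(*)$, $u_0$ is a zero of $T$ for some root. This root is unique, and the zero is simple because ${\rm Re}\,u_0>0$. For nearby values of the parameter, measure $S$ from the zero of $T$. The homogeneous system has the solutions
$$(\cosh kS,\,-T^{-1/2}\sinh kS),\qquad (-\sinh kS,\,T^{-1/2}\cosh kS).$$
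The first is holomorphic. The second has half-integer exponents, starting with $-1/2$.

So $(\alpha,\beta)$ is the sum of a holomorphic part and a part with half-integer exponents in $\nu=u-u_0$. The latter is nonzero because $v$ is singular. Its first nonzero jet coefficient is a multiple of the second solution. Hence $\alpha+p\beta$ has order $e\le-1/2$ in $\nu$, and $XG=P_LV_\psi$ shows that $v$ has order $e-1$. Thus (\ref{eta}) holds on a segment ending at $u_0$, with $\eta=1/(e-1)$.

Let $f$ be entire. The functions in $(*)$ are of regular type at infinity for every root except $(b/2,1)$. For this root $T=\sinh^{-2}u$ and $S=b\cosh u-\log\tanh(u/2)$, and the parameter derivatives of $S$ are polynomials in $\cosh u$. Therefore
$$v=v_0+r_+e^{kb\cosh u}+r_-e^{-kb\cosh u},$$
where $v_0$ is of regular type and $r_\pm$ are rational in $e^u$. If $r_\pm=0$, then $f$ has polynomial growth and is a polynomial. Otherwise one of the exponential terms dominates on the half-line ${\rm Im}\,u=0$ or on ${\rm Im}\,u=\pi$. There (\ref{eta}) holds with $\eta=0$.

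Now put $Z=F_+-P(H_+,L)=\sum_{j\ge1}Z_je^{jk\psi}$ and $Z_0=0$. Then $\D Z=kP_L(H_+,L)B$, that is,
$$p\,\p_uZ_j-\tfrac12a'L^2\p_pZ_j+jkaLZ_j=v'\p_pZ_{j-1}+kv\,\p_LZ_{j-1}+v^jR_j ,$$
where the $R_j$ converge along the path. In the first case $v^j/W'$ tends to infinity like a power of $\nu$, and in the second case like a double exponential. In both cases $(v^j/W')'=v^j(j+\eta+o(1))$. Gronwall's inequality and induction on $j$ give $Z_j=(v^j/W')(Z_j^0+o(1))$, where $Z^0=\sum_{j\ge1}Z^0_jB^j$ satisfies
$$p\,(\eta+B\p_B)Z^0-B\,\p_pZ^0=kP_LB .$$

Fix $L$ and $E=p^2/2+B$ so that $P_L\ne0$. Then $Z^0=B\,y(p)$ for a polynomial $y$, and
$$(1+\eta)\,p\,y-(E-p^2/2)\,y'=kP_L .$$
If $y$ has degree $j$, the left side has degree $j+1$, because $1+\eta+j/2>0$. The right side is a nonzero constant, a contradiction. \hfill$\Box$

\section{A criterion for the integrability}

Put $l=k+\deg f$ and $\kappa=l^2+bk^2$. Since $b>-1$, we have $\kappa>0$. For large ${\rm Re}\,u$ we use the variables $u,p,L,B$, in which
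\begin{equation}\label{D}
\D=p\,\p_u-(W'B+\tfrac12a'L^2)\p_p-kB\,\p_L+(W'p+kaL)B\,\p_B .
\end{equation}
Here $W'=l+\nu_1e^{-u}+\nu_2e^{-2u}+\dots$ and $a=b-4e^{-2u}+\dots$. So $\D=p\,\p_u+\D_0+O(e^{-u})$, where
$$\D_0=-lB\,\p_p-kB\,\p_L+wB\,\p_B,\qquad w=lp+kbL .$$
The operator $\D_0$ annihilates $N=kp-lL$ and $H_0=K_0+B$, where $K_0=(p^2+bL^2)/2$. In the coordinates $N,H_0,w$ we have
$$p=\frac{lw+kbN}{\kappa},\qquad L=\frac{kw-lN}{\kappa},\qquad B=\frac{w_0^2-w^2}{2\kappa},\qquad \D_0=\frac{w^2-w_0^2}{2}\,\p_w,$$
where $w_0^2=2\kappa H_0-bN^2$.

We shall meet the operators $\Lambda_{e,m}=\D_0+ep+mbL$ with $ke\ne lm$. They act on functions of $w$, for fixed generic $N,w_0$. The coefficient of $N$ in $ep+mbL$ is $b(ke-lm)/\kappa\ne0$, so $\Lambda_{e,m}$ cannot remove a pole at $w=\pm w_0$. On polynomials,
\begin{equation}\label{Lam}
\Lambda_{e,m}w^j=\tfrac12(j+c)\,w^{j+1}+\dots,\qquad c=2(le+bkm)/\kappa .
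\end{equation}

Let $\cal N$ be the ring of polynomials in $p,L,B^{\pm1/k}$ with coefficients of regular type at infinity. Its elements are sums of terms $u^je^{eu}Z$. In each class of exponents $e$ modulo $\bf Z$, the {\it leading} term is the one with the highest $e$ and then the highest $j$. We denote by $\ord$ the largest value of ${\rm Re}\,e$.

\begin{lem}\label{ker}
If $(\D_0+ep)Z=0$ with $0\neq Z\in\C[p,L,B^{\pm1/k}]$, then $e=0$ and $Z$ is a polynomial in $N,H_0$. Hence a leading term $u^je^{eu}Z$ with $e\ne0$ of an element of $\cal N$ gives the leading term $u^je^{eu}(\D_0+ep)Z$ of its image under $\D$.
\end{lem}

\noindent{\em Proof.} The operator preserves the classes of powers of $B$ modulo $\bf Z$. If $B^r$ is the lowest power in a class, then $rw+ep=0$. Since $kb\ne0$, we get $r=e=0$. So $Z$ is a polynomial in $N,H_0,w$, and it is independent of $w$. \hfill$\Box$

\medbreak
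Dividing $\D F_+=0$ by $p$ gives a linear system with matrix holomorphic in $e^{-u}$, so $F_+\in\cal N$. By Lemma \ref{ker}, a nonzero solution of $\D Z=0$ in $\cal N$ has a leading term $u^j\Psi(N,H_0)$. The part of this term free of $B$ is nonzero. So {\it a solution is determined by its part free of $B$}. In particular $F_+$ is invariant under $u\mapsto u+2\pi i$, its coefficients are holomorphic in $e^{-u}$, and
\begin{equation}\label{Psi}
F_+=\Psi(N,H_+)+O(e^{-u}),\qquad \Psi(N,K_0)=P(K_0,L),\qquad\Psi_N\ne0 .
\end{equation}

We turn to the lower harmonics and write $V_me^{m\psi}=\tilde V_mB^{m/k}$. They enter (\ref{depth}) through
$$-\{F_+,V_me^{m\psi}\}=(V_m'\,\p_pF_++mV_m\,\p_LF_+)\,e^{m\psi}.$$
At a point $u$ where $\p_pF_+|_{p=0}\ne0$ as a polynomial in $L,B$, we can put $p=0$ in (\ref{depth}). This expresses $V_m'$ linearly through $V_m$, $F^{(\delta_m)}$ and terms with smaller $\delta$. Dividing (\ref{depth}) by $p$, we then get a closed linear differential system for $V_m$ and $F^{(\delta_m)}$.

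By (\ref{Psi}), $\p_pF_+|_{p=0}$ has the nonzero limit $k\Psi_N|_{p=0}$ at infinity. So the system is regular outside a discrete set, and it is Fuchsian at infinity in the unknown $\tilde V_m$. By induction on $\delta$, all $V_m$ and $F^{(\delta)}$ are analytic on some interval of values of $\theta$. Continued from it along a path to ${\rm Re}\,u=+\infty$, they belong to $\cal N$.

\begin{lem}\label{grow}
Fix $\delta_*$ and let $\tau$ be the maximum of $\ord\tilde V_m/\delta_m$ over $0<\delta_m\le\delta_*$. If $\tau>0$, then for some $m$ in this range the number $e=lm/k+\tau\delta_m$ satisfies $le+bkm\le0$.
\end{lem}

\noindent{\em Proof.} Take the smallest $\delta_m$ at which the maximum is attained. The terms of $H$ containing $s$ have negative order. By (\ref{depth}), Lemma \ref{ker} and induction, $\ord F^{(\delta)}<\tau\delta$ for $0<\delta<\delta_m$. So for $\delta=\delta_m$ the sum in (\ref{depth}) has order less than $\tau\delta_m$.

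Let $u^je^{eu}$ be, up to a factor, a leading term of $V_m$ with ${\rm Re}\,e=lm/k+\tau\delta_m$. Let $u^je^{eu+m\psi}Z$, with $Z\in\C[p,L,B^{\pm1}]$, be the corresponding term of $F^{(\delta_m)}$. By Lemma \ref{ker},
$$\Lambda_{e,m}Z=(e\,\p_p+m\,\p_L)\Psi(N,H_0)=(ke-lm)\Psi_N+(ep+mbL)\Psi_H .$$
Thus $\Lambda_{e,m}(Z-\Psi_H)$ is a nonzero constant as a function of $w$. So $Z-\Psi_H$ is a polynomial in $w$, and by (\ref{Lam}) its degree is $-c$. Hence $e$ is real and $le+bkm\le0$. \hfill$\Box$

\begin{theo}\label{crit}
The polynomial $f$ is constant, and $(b,k)$ is one of $(1,1)$, $(3,1)$, $(1,2)$. In the last two cases $s=0$. Moreover, $\ord\tilde V_m\le0$ for $0\le m<k$.
\end{theo}

\noindent{\em Proof.} Since $V$ is real, $V_{-k}$ grows like $e^{lu}$. So $\ord\tilde V_{-k}=2l$, while $\delta_{-k}=4$. Apply Lemma \ref{grow} with $\delta_*=4$. Here $\tau\ge l/2$, so $e\ge l$ and
$$l^2\le le\le-bkm\le|b|k^2 .$$
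As $l\ge k$ and $b>-1$, this gives $b\ge1$ and $\kappa\ge2l^2$. Now apply the lemma with $\delta_*=2$. If $\tau>0$, we would have $m\ge0$ and $e>0$, which contradicts $le+bkm\le0$. This proves the last statement.

The difference $F_+-\Psi(N,H_+)$ has negative exponents only. By (\ref{D}), its image under $\D$ is
$$-\Psi_N\D N=k\Psi_N\left(\nu_1Be^{-u}+(\nu_2B+4L^2)e^{-2u}+\dots\right).$$

Suppose that $\nu_1\ne0$. Then $f$ is not constant and $l\ge2$. By Lemma \ref{ker}, $\Lambda_{-1,0}Z=B$ has a polynomial solution. Here $-c=2l/\kappa$ lies in $(0,1)$, so $\deg Z=1$. But $Z$ vanishes at $w=\pm w_0$, which is impossible. Hence $\nu_1=0$.

Therefore $\Lambda_{-2,0}Z=\nu_2B+4L^2$ has a polynomial solution. Now $-c=4l/\kappa\le2/l$. If $-c=2$, then $l=k=b=1$. Otherwise $\deg Z\le1$, and $Z=-2L^2/p$ at $w=\pm w_0$. The slope $Z'$ is then a nonconstant function of $N$, since it has a pole where $lw_0+kbN=0$. The coefficients of $w^2$ give
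$$\frac{1+c}{2}\,Z'=\frac{4k^2}{\kappa^2}-\frac{\nu_2}{2\kappa}.$$
So $c=-1$, which means $\kappa=4l$, and $\nu_2=2k^2/l$. From $\kappa\ge2l^2$ we get $l\le2$.

If $l=1$, then $k=1$ and $b=3$. If $l=k=2$, then $b=1$. If $l=2$ and $k=1$, the condition $\nu_1=0$ makes $v$ a multiple of $\sinh2u$. Then $\nu_2=0\ne2k^2/l$, so this case does not occur.

Finally let $(b,k)$ be $(3,1)$ or $(1,2)$, so that $2l/\kappa=1/2$ and $\D=p\,\p_u+\D_0+O(e^{-2u})$. Consider in (\ref{depth}) with $\delta=1$ the terms with integer powers of $B$. Their right side comes only from $sL\cosh u/\sinh^2u$ and equals
$$-2se^{-u}\left(kL\Psi_N+(kB+pL)\Psi_H\right)+O(e^{-2u}).$$
By Lemma \ref{ker} these terms of $F^{(1)}$ have no positive exponents. Those with exponent $0$ do not contribute to the exponent $-1$, and the terms with exponent $-1$ contain no powers of $u$.

We have $\Lambda_{-1,0}L=-(kB+pL)$. So if $s\ne0$, the equation $\Lambda_{-1,0}Z=L$ has a polynomial solution. By (\ref{Lam}) it is constant. But $p$ and $L$ are not proportional as functions of $w$, since $\kappa\ne0$. Hence $s=0$. \hfill$\Box$

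\section{The asymmetric body}

In this section $a_1,a_2,a_3$ are distinct. We put $K=\frac12(AM,M)$, $Q=(M,M)$, $\omega=AM$ and $J_j=(M,\gamma^j)$, so that $Q=|J|^2$. The operators $X=\{\cdot,K\}$ and $D=\{\cdot,Q/2\}$ commute with each other and with left translations. On functions of $M$ and $\gamma=g^{-1}e$, where $e$ is a fixed unit vector,
$$X=(M\times\omega,\p_M)+(\gamma\times\omega,\p_\gamma),\qquad D=(\gamma\times M,\p_\gamma).$$

Let ${\cal H}_l$ be the space of spherical harmonics of degree $l$ in $\gamma$. A suitable weighted average $\Pi_{l,e}$ of left translations projects functions on $SO(3)$ onto ${\cal H}_l$. The $l$-th isotypic component of a function is $2l+1$ times the mean of its projections $\Pi_{l,e}$ over $e$.

On the level $Q=1$ the flow of $D$ is $2\pi$-periodic. We write $f^{(m)}$ for the Fourier component of weight $m$, so that $Df^{(m)}=imf^{(m)}$. On $\C[M]\otimes{\cal H}_l$ the map $f\mapsto f^{(m)}$ is a polynomial in $D$, so it makes sense for complex $M$. Each weight space in ${\cal H}_l$ is a line.

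With $P_l$ the Legendre polynomial, $Y_l=Q^{l/2}P_l((M,\gamma)/\sqrt Q)$ is a polynomial with $XY_l=0$. As a function of $\gamma$ it is nonzero for every $M\in\C^3\setminus0$.

\begin{lem}\label{cone}
Let $G\in\C[M]\otimes{\cal H}_l$.

{\rm(a)} If $XG=0$ and $DG=imG$, $m\ne0$, on the complex curve $\Gamma_c=\{Q=1,\,K=c\}$, then $G=0$ on $\Gamma_c$.

{\rm(b)} If $G$ is homogeneous and $XG$ is divisible by a nonzero linear form $\pi$ in $K,Q$, then $G\equiv q(K,Q)Y_l$ modulo $\pi$ for a polynomial $q$.
\end{lem}

\noindent{\em Proof.} (a) Let first $2c\ne a_1,a_2,a_3$. Then $\Gamma_c$ is an elliptic curve with four points removed, and Euler's equations define translations on it.

Along a trajectory, the equation $\dot\gamma=\gamma\times\omega$ has two isotropic solutions $\gamma_\pm$ orthogonal to $M$, with $(\gamma_+,\gamma_-)$ a nonzero constant. If $G\neq0$, then for a suitable choice of the sign and scale, $G$ is the harmonic part of $(\gamma_+,\gamma)^{|m|}(M,\gamma)^{l-|m|}$. So $M$ determines $\gamma_+$ up to a root of unity, and $\log(|\gamma_+|/|\gamma_-|)$ is a continuous function on $\Gamma_c$. Here $|\cdot|$ is the Hermitian norm.

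In imaginary time the derivative of $\log|\gamma_\pm|$ is $-({\rm Re}\,\omega,n_\pm)$, where $n_\pm$ is the unit vector along ${\rm Re}\,\gamma_\pm\times{\rm Im}\,\gamma_\pm$. A real rotation brings $M$ to the form $(i\sinh r,0,\cosh r)$. The isotropic directions orthogonal to it are $(\cosh r,\pm i,-i\sinh r)$. This gives $n_+-n_-=\pm2x/|x|^2$, where $x={\rm Re}\,M$.

So our function is monotone along the flow in imaginary time, with rate $2(Ax,x)/|x|^2\ge2\min a_j$. But a trajectory of this flow which avoids the four removed points is recurrent. This is a contradiction.

If $2c=a_j$, then $\Gamma_c$ consists of two conics through $\pm e_j$, each invariant under $M\mapsto-M$. The function $G(-M,\cdot)$ is annihilated by $X$ and has weight $-m$. Its invariant bilinear pairing with $G(M,\cdot)$ is constant on each conic, and is nonzero unless $G$ vanishes on that conic. At $M=e_j$ we have $X=a_jD$, so $G(e_j,\cdot)=0$. Hence $G=0$.

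(b) We claim that $G$ is proportional to $Y_l$ at each point of the cone $\pi=0$. For $\pi=K-cQ$ this follows from (a), applied to the components $G^{(m)}$.

For $\pi=Q$ consider the elliptic curve $\{Q=0,\,K=1\}$. The monodromy matrices of $\dot\gamma=\gamma\times\omega$ on it fix the isotropic vector $M$, so they are unipotent. A nontrivial such matrix fixes in ${\cal H}_l$ only the multiples of $Y_l=(M,\gamma)^l$. So if the claim fails, the monodromy is trivial.

Then a solution with $(\gamma,M)=0$ and $(\gamma,\gamma)=1$ is single-valued on the curve. Write $M=x+iy$ and $\gamma=n+\eta M$, where $n$ is a real unit vector orthogonal to $x$ and $y$, and $\eta=(\gamma,\bar M)/|M|^2$. In real time
$$\dot\eta=\frac{(\omega-\bar\omega,\ \bar M\times n)}{|M|^2},\qquad {\rm Im}\,\dot\eta=\pm\frac{(Ay,y)}{|y|^2}.$$
This again contradicts recurrence, and the claim is proved.

Thus $G=qY_l$ on the cone, where $q$ is homogeneous, regular outside the origin, and $Xq=0$. The curves considered above are connected and symmetric under $M\mapsto-M$, and $q$ is constant on them. So $q$ is a multiple of an integer power of $Q$, respectively of $K$. The power is nonnegative by regularity. Since $\pi$ has no multiple factors, (b) follows. \hfill$\Box$

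\medbreak
Repeated division by $Q$ shows that the kernel of $X$ in $\C[M]\otimes{\cal H}_l$ is $\C[K,Q]Y_l$. Using the projections $\Pi_{l,e}$, we see that every polynomial integral of the free motion on $T^*SO(3)$ is a polynomial in $K,J_1,J_2,J_3$.

\begin{prop}\label{asym}
Let $V$ be smooth on $SO(3)$. Suppose that $XG=d(K,J)\,DV$, where $G$ is a polynomial in $M$ with smooth coefficients, and $d\ne0$ is a polynomial homogeneous in $M$. Then $V$ has the form (\ref{Bog}).
\end{prop}

\noindent{\em Proof.} The rotations through $\pi$ about the principal axes, together with the identity, form a group which preserves $X,D,K,J$. So we may assume that $V$ and $G$ transform by a character $\chi$ of this group. Fix $l\geq1$ and $e$, and put $v=\Pi_{l,e}V$. Fix also $m\ne0$.

{\it Resonant trajectories.} Order the axes so that $a_2$ is the middle value. Consider the real trajectories $M(t)$ with $Q=1$, $K=c$ which go around the first axis. After a half-period $T$ the vector $M$ is turned through $\pi$ about this axis by a rotation $\sigma$. The point of the phase space is changed by $\sigma$ and by the flow of $D$ through the precession angle
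$$\Delta(c)=\int_0^T\frac{a_2M_2^2+a_3M_3^2}{M_2^2+M_3^2}\,dt\ \ge\ T\min a_j .$$
As we approach the separatrix, $\Delta\to\infty$. Hence $\chi(\sigma)e^{im\Delta(c)}=1$ for infinitely many $c$. We discard the finitely many $c$ for which $d(c,J)$ vanishes on the whole sphere $|J|=1$.

For the remaining $c$, the function $G^{(m)}$ is $T$-periodic along every motion. From $XG^{(m)}=im\,d\,V^{(m)}$ we get $\int_0^TV^{(m)}dt=0$ for all initial positions of the body. Applying $\Pi_{l,e}$, we get $\int_0^Tv^{(m)}dt=0$.

{\it A solution for resonant $c$.} We use Jacobi's solution of the free motion, see \cite{W}. The vector $M(t)$ is elliptic, with half-periods $T$ and $T'$, and each half-period acts on $M$ by a rotation of our group. It has one simple pole in the parallelogram spanned by $T,T'$. The matrix $g(t)$ is meromorphic, with simple poles at the poles of $M$.

Let $h(t)\in{\cal H}_l$ be a nonzero solution of $Xh=0$ of weight $m$, and write $v^{(m)}=\phi(t)h(t)$. Then $\phi$ is meromorphic, with poles of order bounded in terms of $l$, and
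$$\phi(t+T)=\phi(t),\qquad\phi(t+T')=\mu\,\phi(t),\qquad\int_0^T\phi\,dt=0 .$$
Here the multipliers are those of $h^{-1}$ times the values of $\chi$. We have $\mu\ne1$, since otherwise $h$ would be elliptic, contrary to Lemma \ref{cone}(a).

Integration around the parallelogram shows that $\phi$ has no residues. So $\phi$ has a meromorphic $T$-periodic primitive $\Phi$. Since $\mu\ne1$, we can add a constant so that $\Phi(t+T')=\mu\Phi(t)$. Then $U=\Phi h$ is elliptic. It is therefore a polynomial in $M$ of degree bounded in terms of $l$, and $XU=v^{(m)}$ on $\Gamma_c$.

{\it A global solution.} For polynomials $U$ of bounded degree, the equation $XU=v^{(m)}$ on $\Gamma_c$ is a finite linear system with coefficients polynomial in $c$. It is solvable for infinitely many $c$, hence over $\C(c)$. Multiply by $im$, sum over $m$, clear denominators, take the part even in $M$ and homogenize by means of $Q$. We obtain
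$$XU=d_1(K,Q)\,Dv,\qquad U\in\C[M]\otimes{\cal H}_l,$$
with $U$ and $d_1\ne0$ homogeneous.

By Lemma \ref{cone}(b) we may subtract from $U$ an integral $qY_l$ and cancel any linear factor of $d_1$. Finally $d_1=1$, and $U\in{\cal H}_l$ does not depend on $M$.

Now $XU=Dv$ says that $v-a_jU$ is invariant under rotations about the $j$-th axis. So $v-a_jU=c_jP_l(\gamma_j)$ for $j=1,2,3$, and
$$(a_2-a_3)c_1P_l(\gamma_1)+(a_3-a_1)c_2P_l(\gamma_2)+(a_1-a_2)c_3P_l(\gamma_3)=0 .$$
The normalized Gram matrix of the functions $P_l(\gamma_j)$ has the eigenvalues $1+2P_l(0)$ and $1-P_l(0)$. For $l\ne2$ it is nondegenerate, so $v=0$.

For $l=2$ its kernel is a line, so $v$ is determined up to a factor. The pair $v=(A^{-1}\gamma,\gamma)$, $U=-(A\gamma,\gamma)/\det A$ is a solution, up to additive constants. Taking the mean over $e$, we get (\ref{Bog}). \hfill$\Box$

\section{Smooth integrable potentials}

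\noindent{\em Proof of Theorem \ref{th1}.} The four cases are known to be integrable, see \cite{BM,Gor}. For completeness, let $b=1$, $\gamma_\pm=\gamma_1\pm i\gamma_2$ and $V=2\,{\rm Re}(c\gamma_++c'\gamma_+^2)$. Then $\xi=(M_1-iM_2)^2-4c\gamma_-+4c'\gamma_3^2$ satisfies $\dot\xi=2iM_3\xi-8ic's\gamma_3$. So $|\xi|^2$ is an integral in cases 2 and 4.

Conversely, suppose that $V$ is not a function of $\gamma_3$, and apply Theorem \ref{crit}. It remains to show that $V_0$ is constant and, if $k=2$, that $V_1$ is a multiple of $\sinh u$.

Put $q=-\coth^2u$ and $z=p\tanh u$. Then $H_+=\frac12(1+b)L^2+\frac12q(L^2-z^2)+B$, and its flow is
$$\dot q=2q(1+q)z,\qquad\dot z=(1+q)(L^2-z^2)-kB,$$
$$\dot L=-kB,\qquad\dot B=kB\left((1+b)L+q(L-z)\right).$$
Differentiation shows that it has the following integral $F_*$:
$$\begin{array}{ll}
q(L-z)^2\left(q(L+z)^2-4B\right)&\mbox{for }(b,k)=(1,1),\\[2pt]
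q(L-z)\left(L(L+z)+B\right)&\mbox{for }(b,k)=(3,1),\\[2pt]
q^2(L-z)^2\left((L+z)^2+4B\right)&\mbox{for }(b,k)=(1,2).
\end{array}$$

By (\ref{Psi}), the polynomial $P(K_0,L)$ is invariant under $p\mapsto-p$, and under the reflection $w\mapsto-w$ which fixes $N$. These reflections generate a dihedral group of order $8$ for $b=1$ and of order $6$ for $b=3$. Its invariants are generated by $K_0$ together with $(p^2-L^2)^2$, respectively $L(p^2-L^2)$. Up to sign, these are the limits at infinity of the parts of $H_+$ and $F_*$ free of $B$. An integral of $H_+$ is determined by this part, so
$$F_+=\Phi(H_+,F_*),\qquad\p_pF_+=p\,\Phi_1+\Phi_2\,\p_pF_* ,$$
where $\Phi$ is a polynomial with partial derivatives $\Phi_1$ and $\Phi_2\ne0$.

Let $q\ne0,\infty$ and $p=0$. Then $\p_pF_*$ is a nonzero multiple of $LB$ or of $B$. The polynomial $F_*$ is nonzero and divisible by $L$, so it is algebraically independent of $H_+$. Hence $\p_pF_+|_{p=0}\ne0$. The linear systems of Section 3 for the $V_m$ are therefore regular everywhere except at the poles $u\in\pi i\bf Z$ and the equator $u\in\pi i/2+\pi i\bf Z$.

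We show that $V_0$ is analytic at these points too. Let $\nu=u-u_0$. At the equator substitute $p=\nu\tilde p$, $L=\tilde L$, and at a pole $p=\tilde p$, $L=\nu\tilde L$. By (\ref{D}), the operator $\D$, respectively $\nu\D$, takes the form $\tilde p\,\nu\p_\nu+\D'$, where $\D'$ contains no $\p_\nu$ and is holomorphic in $\nu$. The function $H_+$ tends to $B$ plus a quadratic form in $\tilde p,\tilde L$.

Up to a constant factor, the leading coefficient of $F_*$ in $\nu$ is in every case one of
$$(\tilde L-\tilde p)^2B,\qquad(\tilde L-\tilde p)B,\qquad(\tilde L-\tilde p)\left(\tilde L(\tilde L+\tilde p)+B\right),$$
$$(\tilde L-\tilde p)^2\left((\tilde L+\tilde p)^2+4B\right).$$
At $\tilde p=0$ each of these is nonzero, is divisible by $\tilde L$, and has a nonzero derivative in $\tilde p$. So the leading coefficient of $\Phi_2\,\p_pF_*$ does not vanish at $\tilde p=0$.

By Proposition \ref{fin}, $V_1$ is analytic. So (\ref{depth}) shows that $F^{(1)}$ is of regular type, and for $\delta=2$ it reads
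$$\D\left(F^{(2)}-V_0\Phi_1\right)=V_0'\,\Phi_2\,\p_pF_*+R ,$$
with $R$ of regular type. Putting $\tilde p=0$ we eliminate $V_0'$. Dividing by $\tilde p$ we then get a Fuchsian system for $F^{(2)}-V_0\Phi_1$. Hence $V_0$ is of regular type on each side of $u_0$. Being smooth, it is analytic.

Thus for $0\le m<k$ we have $V_m=\sinh^mu\;f_m(\cosh u)$, where $f_m$ is analytic near $[-1,1]$, and $V_m$ continues to the half-plane ${\rm Re}\,u>0$. So $f_m$ is entire. By Theorem \ref{crit} we have $\ord\tilde V_m\le0$, and $l=k$. Hence $f_m$ grows at most like a power of the logarithm, and is constant.

The pair $(b,k)=(1,1)$ now gives case 2, the pair $(3,1)$ gives case 3, and the pair $(1,2)$ gives case 4. \hfill$\Box$

\bigbreak
\noindent{\em Proof of Theorem \ref{th2}.} Sufficiency is proved in \cite{Bo}. For necessity, the leading forms of the elements of $\C[H,F_1,F_2]$ span a Poisson commutative algebra $\cal S$. By Section 4, ${\cal S}\subset\C[K,J]$.

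Since $H,F_1,F_2$ are independent, the elements of $\cal S$ of degree at most $r$ form a space of dimension at least ${\rm const}\cdot r^3$. If $\cal S$ had transcendence degree at most two, its restriction to a generic plane in the space of $(K,J)$ would be injective, and this dimension would be $O(r^2)$. So there are leading forms $f,f'\in\cal S$ with $K,f,f'$ independent.

Let $F$ be an integral with leading form $f$ of degree $n$, and let $F_{n-2}$ be its part of degree $n-2$. Then $XF_{n-2}+\{f,V\}=0$, that is,
$$X(F_{n-2}-f_KV)=\sum_j\frac{\p f}{\p J_j}\,\{V,J_j\}.$$
The same holds for $f'$.

The gradients $\nabla_Jf$ and $\nabla_Jf'$ are independent. The relation $\{f,f'\}=0$ says that $(J,\nabla_Jf\times\nabla_Jf')=0$. Hence $d\cdot J=q\,\nabla_Jf+q'\,\nabla_Jf'$ for homogeneous polynomials $d\ne0$, $q$, $q'$ in $K,J$.

Since $DV=\sum J_j\{V,J_j\}$, a combination of the two equations has the form $XG=d\cdot DV$. Now Proposition \ref{asym} applies. \hfill$\Box$

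\bigbreak
\noindent{\em Proof of Corollary \ref{cor}.} The three cases are classical, see \cite{BM}. Let $F$ be a polynomial integral independent of $H$ and $s$.

If exactly two moments of inertia coincide, then $F$ is independent of $H$ on some level $O_s$ with $s\ne0$. Theorem \ref{th1} leaves only the cases of Lagrange and Kovalevskaya.

If the moments are distinct, lift $H,s,F$ to $T^*SO(3)$ by putting $\gamma=\gamma^3$. They commute and are independent, so $V$ has the form (\ref{Bog}). The function $V$ determines the traceless part of $(c_{ij})$. This part is therefore invariant under rotations about $e_3$, and $V=c\,(A^{-1}\gamma,\gamma)$ up to a constant. \hfill$\Box$

\begin{thebibliography}{99}
\bibitem{Bo} O. I. Bogoyavlensky, New integrable problem of classical mechanics, Comm. Math. Phys. 94 (1984), 255--269.
\bibitem{BKF} A. V. Bolsinov, V. V. Kozlov, A. T. Fomenko, The Maupertuis principle and geodesic flows on the sphere arising from integrable cases in the dynamics of a rigid body, Russian Math. Surveys 50 (1995), 473--501.
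\bibitem{BMMT} A. Bolsinov, V. S. Matveev, E. Miranda, S. Tabachnikov, Open problems, questions and challenges in finite-dimensional integrable systems, Phil. Trans. R. Soc. A 376 (2018), 20170430.
\bibitem{BM} A. V. Borisov, I. S. Mamaev, Rigid Body Dynamics, De Gruyter, 2018.
\bibitem{DM} H. R. Dullin, V. S. Matveev, A new integrable system on the sphere, Math. Res. Lett. 11 (2004), 715--722.
\bibitem{Gor} D. N. Goryachev, New cases of integrability of Euler's dynamical equations, Warsaw Univ. Izv. 3 (1916), 1--13.
\bibitem{Hu} \'E. Husson, Recherche des int\'egrales alg\'ebriques dans le mouvement d'un solide pesant autour d'un point fixe, Ann. Fac. Sci. Toulouse (2) 8 (1906), 73--152.
\bibitem{Kov} S. Kowalevski, Sur le probl\`eme de la rotation d'un corps solide autour d'un point fixe, Acta Math. 12 (1889), 177--232.
\bibitem{K24} V. V. Kozlov, On the Poincar\'e problem of the third integral of the equations of rotation of a heavy asymmetric top, Izv. Math. 88 (2024), 1173--1184.
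\bibitem{KO} V. V. Kozlov, D. A. Onishchenko, Nonintegrability of Kirchhoff's equations, Soviet Math. Dokl. 26 (1982), 495--498.
\bibitem{KT1} V. V. Kozlov, D. V. Treshchev, Nonintegrability of the general problem of rotation of a dynamically symmetric heavy rigid body with a fixed point I, II, Vestnik Moskov. Univ. Ser. 1 Mat. Mekh. 1985, no. 6, 73--81; 1986, no. 1, 39--44.
\bibitem{KT2} V. V. Kozlov, D. V. Treshchev, Polynomial integrals of Hamiltonian systems with exponential interaction, Math. USSR Izv. 34 (1990), 555--574.
\bibitem{MP} A. J. Maciejewski, M. Przybylska, Differential Galois approach to the non-integrability of the heavy top problem, Ann. Fac. Sci. Toulouse (6) 14 (2005), 123--160.
\bibitem{Se} E. N. Selivanova, New families of conservative systems on $S^2$ possessing an integral of fourth degree in momenta, arXiv:dg-ga/9712018.
\bibitem{W} E. T. Whittaker, A Treatise on the Analytical Dynamics of Particles and Rigid Bodies, 4th ed., Cambridge, 1937, Chapter VI.
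\bibitem{Y} H. M. Yehia, Kovalevskaya's integrable case: generalizations and related new results, Regul. Chaotic Dyn. 8 (2003), 337--348.
\bibitem{Z} S. L. Ziglin, Branching of solutions and nonexistence of first integrals in Hamiltonian mechanics I, II, Funct. Anal. Appl. 16 (1982), 181--189; 17 (1983), 6--17.
\end{thebibliography}

\end{document}
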